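\documentclass[11pt, leqno]{amsart}
\usepackage{mathrsfs,amsfonts,amssymb,amsmath,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Optimal regularity of limit shapes]{Optimal regularity of limit shapes and their free boundaries for Monge-Amp\`ere surface tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

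\begin{abstract}
We determine the interior regularity of minimizers of $\int\sigma(Dh)$ in the plane when $\sigma$ solves a Monge-Amp\`ere equation on a polygon with finitely many Dirac masses. These minimizers are the limit shapes of dimer models. For arbitrary domains and boundary values, we prove that they are $C^{1,1/3}$ away from the obstacles, and that this exponent is optimal. We also prove that, near each of its interior points, the boundary of the liquid region is a real analytic arc, a pair of tangent analytic arcs or an ordinary cusp, unless it contains a straight segment joining that point to the boundary of the domain. The last alternative occurs and can destroy analyticity. The main new tool is a sharp gradient estimate for the complex Burgers equation with a free boundary.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper deals with the regularity of the solution $h$ to the variational problem
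\begin{equation}\label{VP}
\min\Big\{\int_\Omega\sigma(Dh)\,dz:\ h\in C^{0,1}(\overline\Omega),\ Dh\in N\text{ a.e.},\ h=h_0\text{ on }\p\Omega\Big\},
\end{equation}
whose integrand is the convex Aleksandrov solution $\sigma\in C(N)$ to
\begin{equation}\label{MA}
\det D^2\sigma=1+\sum_{q\in\mathscr G}c_q\delta_q\quad\text{in }N^o,\qquad \sigma=L\quad\text{on }\p N.
\end{equation}
Here $N\subset\R^2$ is a compact convex polygon with interior $N^o$, the set $\mathscr G\subset N^o$ of gas slopes is finite and possibly empty, $c_q>0$, and $L$ is convex and piecewise affine on $\p N$. We write $\mathscr P$ for the finite set consisting of the corners of $N$ and the points of $\p N$ where $L$ is not differentiable. The domain $\Omega\subset\R^2$ is bounded and Lipschitz. The competitors in (\ref{VP}) are called admissible, and our only assumption on $h_0$ is that there is one.

Up to a constant factor, the surface tension of every periodic planar bipartite dimer model solves (\ref{MA}), and $h$ is the limit shape of the corresponding random surfaces; see \cite{CKP, KOS, KO}. In his study of sharp boundary estimates for $\det D^2u=|u|^q$, Le \cite[Proposition 6.1]{L1} showed that the normal derivative of $\sigma$ blows up logarithmically at $\p N\setminus\mathscr P$. The question on gradient blow-up for $q\geq n-2$ raised there has since been answered in \cite{L2, Gu}. We turn to the question that motivates the study of $\sigma$: how regular are the limit shapes, and the curves that separate their phases?

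Let $\underline h$ and $\overline h$ be the smallest and the largest admissible functions, called the obstacles, and set
\[\Omega_0:=\{z\in\Omega:\ \underline h(z)<h(z)<\overline h(z)\},\qquad \delta(p):=\dist(p,\p N\cup\mathscr G).\]
The following is known.
\begin{enumerate}
\item[(1)] De Silva and Savin \cite[Theorems 1.3 and 4.1]{DS} treated arbitrary boundary values. They proved that $h\in C^1(\Omega_0)$. They also proved that $\dist(Dh,\p N)$ has a continuous representative in $\Omega$, and that $h$ is $C^1$ where this function is positive.
\end{enumerate}
In particular, $\delta(Dh)$ is continuous. The liquid region and the free boundary are
\[\LL:=\{z\in\Omega:\ \delta(Dh(z))>0\},\qquad \FF:=\p\LL\cap\Omega.\]
The set $\FF$ is made of the frozen boundaries (arctic curves) and the boundaries of the gas regions.
\begin{enumerate}
\item[(2)] Kenyon and Okounkov \cite{KO} reduced the Euler-Lagrange equation in $\LL$ to the complex Burgers equation. For lozenge tilings of a class of polygons, they showed that $\p\LL$ is algebraic.
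\item[(3)] Astala, Duse, Prause and Zhong \cite{ADPZ} treated all solutions of (\ref{MA}), for a natural class of polygonal domains with piecewise affine boundary values. They showed that $\p\LL$ is algebraic, with only cusps and tacnodes as singularities, and they proved the Pokrovsky-Talapov law. Their analysis, including its local part, rests on uniformizing a finitely connected liquid domain.
\end{enumerate}
For general boundary values nothing is known in advance about the topology of $\LL$. To our knowledge, (1) has remained the best regularity result in that generality.

Our first theorem gives the optimal form of both statements in (1).

\begin{thm}[Optimal regularity of limit shapes]\label{thm1}
Let $h$ be the minimizer of (\ref{VP}). Then:
\begin{enumerate}
\item[(i)] $\delta(Dh)^3$ is locally Lipschitz in $\Omega$;
\item[(ii)] $h\in C^{1,1/3}_{\rm loc}(\Omega_0)$.
\end{enumerate}
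\end{thm}

Part (i) holds across the whole free boundary, even where $Dh$ is discontinuous. The set $\Omega_0$ in (ii) contains every point where $\dist(Dh,\p N)>0$, so it contains the gas regions together with their boundaries in $\Omega$.

Our second theorem describes the free boundary. We write $z=(x,y)$, and $f\approx g$ means that $f/g$ lies between two positive constants.

\begin{thm}[Structure of the free boundary]\label{thm2}
Let $h$ be the minimizer of (\ref{VP}) and let $z_0\in\FF$. Then exactly one of the following holds.
\begin{enumerate}
\item[(A)] In suitable orthonormal coordinates centered at $z_0$, the set $\LL$ coincides near the origin with one of the following:
\begin{enumerate}
\item[(a)] $\{y>g(x)\}$, where $g$ is real analytic, $g(0)=g'(0)=0$ and $g''(0)>0$;
\item[(b)] $\{y>g_1(x)\}\cup\{y<g_2(x)\}$, where $g_1$ and $-g_2$ are as in (a);
\item[(c)] the complement of the closed thin region bounded by a real analytic cusp $t\mapsto(c_1t^2+O(t^3),\,c_2t^3+O(t^4))$, where $c_1c_2\neq0$.
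\end{enumerate}
\item[(B)] $\FF$ contains a straight segment from $z_0$ to $\p\Omega$, and $h$ is affine along it.
\end{enumerate}
For small $y>0$, we have $\delta(Dh(0,y))\approx y^{1/2}$ in cases (a) and (b), and $\delta(Dh(0,y))\approx y^{1/3}$ in case (c). In cases (a) and (b), if the tangent line is not perpendicular to a side of $N$, then the Pokrovsky-Talapov law holds:
\begin{equation}\label{PT}
h(0,y)=h(0,0)+ay+by^{3/2}+O(y^2)\quad\text{as }y\to0^+,\qquad\text{with }b\neq0.
\end{equation}
\end{thm}

A covering argument gives the following consequence.

\begin{cor}[Finiteness]
Every compact connected component of $\FF$ is a finite union of real analytic arcs, with finitely many cusps and tangencies as its only singularities. If $\FF$ contains no segment ending on $\p\Omega$, then each compact subset of $\Omega$ meets only finitely many components of $\LL$ and of $\Omega\setminus\overline\LL$.
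\end{cor}

Both theorems are sharp for every surface tension.

\begin{prop}[Sharpness]\label{sharp}
For every solution $\sigma$ of (\ref{MA}), there are minimizers $h_1,h_2$ in a disk centered at the origin such that, in suitable orthonormal coordinates:
\begin{enumerate}
\item[(i)] the origin lies in the set $\Omega_0$ of $h_1$, and $\delta(Dh_1(0,y))\approx|y|^{1/3}$; thus neither $Dh_1$ nor $\delta(Dh_1)$ is $C^\alpha$ near the origin for any $\alpha>1/3$;
\item[(ii)] the free boundary of $h_2$ is the graph $y=\min\{0,4x^3/27\}$, which is not $C^3$.
\end{enumerate}
\end{prop}

\begin{rem}
The classification (a)--(c) and the law (\ref{PT}) are those found in \cite{ADPZ} for natural polygons. Theorem \ref{thm2} says that the segments in (B) are the only obstruction to them for arbitrary boundary values. We do not give a finer description of $\FF$ along these segments. The theorem may be compared with Sakai's theorem \cite{S} on boundaries having a Schwarz function.
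\end{rem}

Let us indicate the ideas of the proofs. As in \cite{KO, ADPZ}, the slope $Dh$ determines a function $\gamma$ on $\LL$ with $\gamma_x+\gamma\gamma_y=0$ and $\im\gamma>0$, which becomes real on $\FF$. We prove that $\gamma$ is continuous up to $\FF$ and that $(\im\gamma)^2|D\gamma|$ is locally bounded. For the global solutions given by free convolution with a semicircle law, an estimate of this kind is due to Biane \cite{B}, who used an integral representation. No such representation is available here. Instead we show that if the estimate failed, then a certain harmonic function would have a saddle point whose nodal domains could not fit in the plane. Counting nodal domains in this way goes back to the Rad\'o-Kneser-Choquet theorem; see \cite{D}.

For Theorem \ref{thm2}, we view $\LL$ as a holomorphic curve in the space of complex lines, as in \cite{KO}, and continue this curve across the real lines by the reflection principle of Alexander \cite{A}. This requires no information on the topology of $\LL$, and it can fail only in case (B).

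The paper is organized as follows. Section \ref{sec2} recalls the conformal description of $\sigma$ and the Burgers equation. The gradient estimate is proved in Section \ref{sec3}, and the free boundary of a solution of the Burgers equation is studied in Section \ref{sec4}. We prove Theorems \ref{thm1} and \ref{thm2} in Section \ref{sec5}, and Proposition \ref{sharp} in Section \ref{sec6}.

\section{Surface tensions and the complex Burgers equation}\label{sec2}

The material of this section is essentially contained in \cite{KO, ADPZ}. We include the arguments in the form that we need. Let $\HH$ be the open upper half-plane, and let
\[\varrho(w):=\frac{\im w}{1+|w|^2}\qquad\text{for }w\in\HH.\]
This is comparable to the spherical distance from $w$ to $\R\cup\{\infty\}$.

\subsection{The conformal structure of $\sigma$}
The function $\sigma$ is strictly convex in $N^o$ and smooth in $N^*:=N^o\setminus\mathscr G$; see \cite{F}. We extend it by $+\infty$ outside $N$. The blow-up of the normal derivative in \cite[Proposition 6.1]{L1} implies that
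\begin{equation}\label{empty}
\p\sigma(p)=\emptyset\qquad\text{for all }p\in\p N\setminus\mathscr P.
\end{equation}
On $N^*$, define
\[\zeta_1:=\sigma_{1}-ip_2,\qquad\zeta_2:=\sigma_2+ip_1,\qquad\Gamma:=\frac{\sigma_{12}+i}{\sigma_{11}}\in\HH,\]
where subscripts on $\sigma$ denote derivatives. The equation $\det D^2\sigma=1$ gives
\begin{equation}\label{dzeta}
d\zeta_2=\Gamma\,d\zeta_1.
\end{equation}

\begin{lem}\label{conf}
There are a bounded domain $\Sigma\subset\C$ whose boundary consists of finitely many disjoint circles, a finite set $T\subset\p\Sigma$, and a diffeomorphism $\bp:\Sigma\to N^*$, such that $\zeta_1,\zeta_2,\Gamma$ are holomorphic as functions on $\Sigma$, and the following hold.
\begin{enumerate}
\item[(i)] $\Gamma$ extends meromorphically across $\p\Sigma$. It maps $\p\Sigma$ into $\R\cup\{\infty\}$ and is locally injective at each point of $\p\Sigma$.
\item[(ii)] $\zeta_1,\zeta_2$ extend holomorphically across $\p\Sigma\setminus T$, where $(d\zeta_1,d\zeta_2)\neq0$. On $\p\Sigma\setminus T$, the map $\bp$ is locally constant with values in $\mathscr P\cup\mathscr G$.
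\item[(iii)] At $s_0\in T$, the cluster set of $\bp$ is a nondegenerate segment in a side of $N$. The lines of slope $\Gamma(s_0)$ are perpendicular to this side.
\item[(iv)] $\delta\circ\bp$ has bounded gradient in $\Sigma$, and $\delta\circ\bp\approx\dist(\cdot,\p\Sigma)\approx\varrho\circ\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
The multivalued map $p\mapsto p+\p\sigma(p)$ is onto $\R^2$ and has a $1$-Lipschitz inverse. By (\ref{empty}), it restricts to a diffeomorphism from $N^*$ onto the complement of the disjoint closed convex sets
\[K_p:=p+\p\sigma(p),\qquad p\in\mathscr P\cup\mathscr G.\]
For $p\in\mathscr G$, the set $K_p$ is compact with positive area. For $p\in\mathscr P$, it is empty or unbounded.

The complex conjugate of $p+D\sigma(p)$ is $\xi:=\zeta_1-i\zeta_2$. By (\ref{dzeta}), the functions $\zeta_1,\zeta_2,\Gamma$ are holomorphic in $\xi$. Hence $p=(\im\zeta_2,-\im\zeta_1)$ is a bounded harmonic function of $\xi$. The sets $K_p$ with $p\in\mathscr P$ are not all empty, because otherwise $p$ would have a limit as $\xi\to\infty$, whereas it accumulates on all of $\p N$.

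Thus the complement of $\xi(N^*)$ in the Riemann sphere consists of finitely many nondegenerate, locally connected continua. By Koebe's theorem, $\xi(N^*)$ is the conformal image of a circle domain $\Sigma$. The conformal map extends continuously to $\overline\Sigma$, and the preimage $T$ of $\infty$ is finite; see \cite[Theorem 2.1 and Proposition 2.5]{P}. The induced map $\bp$ is continuous on $\overline\Sigma\setminus T$, and it is locally constant on $\p\Sigma\setminus T$ with values in $\mathscr P\cup\mathscr G$. By reflection, $\zeta_1$ and $\zeta_2$ extend across $\p\Sigma\setminus T$.

Near $s_0\in T$, choose a coordinate $s$ in which $s_0=0$ and $\Sigma$ is the upper half-disk. If $p^\pm$ are the values of $\bp$ on the two real half-axes, then
\begin{equation}\label{arg}
\bp(s)=p^++\frac{p^--p^+}{\pi}\arg s+\mathbf q(s),
\end{equation}
where $\mathbf q$ is harmonic near $0$ and vanishes on the real axis. Since $\xi$ is unbounded near $s_0$, we have $p^+\neq p^-$. The cluster set $[p^-,p^+]$ lies in $\p N\cup\mathscr G$, hence in a side $E$ of $N$. By (\ref{arg}), the pair $(d\zeta_1,d\zeta_2)$ has a simple pole at $s_0$ whose residue is a real vector perpendicular to $p^--p^+$. This proves (iii).

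The forms $d\zeta_1,d\zeta_2$ are meromorphic near $\overline\Sigma$ and real along $\p\Sigma$, so the same is true of their ratio $\Gamma$. As $\Gamma(\Sigma)\subset\HH$, it has no critical point on $\p\Sigma$. This proves (i) and the last comparison in (iv).

Let $\ell$ be the distance to the line through a side of $N$. Then $\ell\circ\bp$ is positive and harmonic in $\Sigma$, so $\ell\circ\bp\geq c\dist(\cdot,\p\Sigma)$. Hence $(d\zeta_1,d\zeta_2)\neq0$ at the boundary points where $\bp\in\mathscr P$. The same holds where $\bp=q\in\mathscr G$. Indeed, if $d\xi$ vanished at such a point, then the complement of $K_q$ would contain small sectors with vertex on $\p K_q$ and angle arbitrarily close to $2\pi$, which is impossible for a convex set with interior. This proves (ii), and it proves (iv) away from $T$.

Near $s_0\in T$, the function $\ell\circ\bp$ associated with the side $E$ is smooth and comparable to $\im s$. By (\ref{arg}), those associated with the other sides are at least $(c/|s|-C)\im s$. So $\delta\circ\bp$ equals the first one near $s_0$, and (iv) follows.
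\end{proof}

\subsection{The complex Burgers equation}

\begin{defn}\label{fbs}
Let $U\subset\R^2$ be open and bounded. A \emph{free boundary solution} in $U$ is a pair $(\LL,\gamma)$, where $\LL\subset U$ is open and $\gamma=u+iv:\LL\to\HH$ is smooth, such that
\begin{equation}\label{Burg}
\gamma_x+\gamma\gamma_y=0\quad\text{in }\LL,
\end{equation}
and $\varrho(\gamma(z))\to0$ as $z$ tends to any point of $\FF:=\p\LL\cap U$.
\end{defn}

In its liquid region, the minimizer $h$ is a $C^1$ solution of the elliptic equation $\operatorname{div}D\sigma(Dh)=0$, so it is smooth there. This equation and $h_{xy}=h_{yx}$ are the real and imaginary parts of
\[\p_x\zeta_1(Dh)+\p_y\zeta_2(Dh)=0.\]
By (\ref{dzeta}), the function $\zeta_1(Dh)$ is annihilated by $\p_x+\gamma\p_y$, where $\gamma:=\Gamma(Dh)$. Locally $\Gamma$ is a holomorphic function of $\zeta_1$, so $\gamma$ satisfies (\ref{Burg}). By Lemma \ref{conf}(iv),
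\begin{equation}\label{compare}
\delta(Dh)\approx\varrho(\gamma)\quad\text{in }\LL.
\end{equation}
Since $\delta(Dh)$ is continuous, $(\LL,\gamma)$ is a free boundary solution in $\Omega$.

We record two properties of an arbitrary free boundary solution.

First, $\gamma(z)$ should be regarded as the slope of a complex line through $z$. Definition \ref{fbs} is invariant under translations, dilations and rotations of the plane. Rotations act on slopes by the M\"obius maps of $\HH$ that fix $i$, and they preserve $\varrho$. The passage from $h$ to $\gamma$ commutes with rotations.

Second, $\LL$ is a Riemann surface whose holomorphic functions are the solutions of $F_x+\gamma F_y=0$. Indeed, these are the functions with $dF=F_y(dy-\gamma\,dx)$, and $y-y_0-\gamma\,(x-x_0)$ is such a function which is a local coordinate at $(x_0,y_0)$. In particular,
\[\gamma\qquad\text{and}\qquad Z:=y-\gamma x\]
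are holomorphic. The words ``holomorphic'' and ``harmonic'' on $\LL$ refer to this structure. Note that $\im Z=-vx$.

\section{A sharp gradient estimate}\label{sec3}

In this section and the next one, $(\LL,\gamma)$ is an arbitrary free boundary solution in $U$.

We first show that, where $\gamma$ is almost real, the set $\LL$ contains long paths that follow its direction.

\begin{lem}[Approximate characteristics]\label{path}
Let $0<\kappa\leq1/20$. Suppose that $B_{2r}(0)\subset U$ and $\varrho(\gamma)\leq\kappa/2$ in $\LL\cap B_{2r}(0)$. Suppose also that $0\in\LL$ and $\gamma(0)=iv_0$ with $v_0\leq1$. Then there is a path in $\LL\cap R$, where $R:=(-r,r)\times(-6\kappa r,6\kappa r)$, which joins $\{x=-r/2\}$ to $\{x=r/2\}$ and along which $|\gamma|\leq3\kappa$.
\end{lem}

\begin{proof}
We may assume that $r=1$. At points of $\LL\cap\overline R$ where $|\gamma|\leq1$, we have $v\leq2\varrho(\gamma)\leq\kappa$. In particular, $v_0\leq\kappa$. Let $V$ be the component containing $0$ of the set $\{z\in\LL\cap R:|u|<2\kappa,\ v<2\kappa\}$. On $\overline V\cap\LL$ we have $v\leq\kappa$ and $|\gamma|\leq3\kappa$. Consider the harmonic function
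\begin{align*}
\Psi&:=\im\big(\gamma Z^2+\gamma^3+2\kappa^2Z\big)\\
&=v\big[(y-2ux)^2-(u^2+v^2)x^2+3u^2-v^2-2\kappa^2x\big].
\end{align*}
On $\overline V\cap\LL$, it satisfies
\[\Psi\geq v\big[(y-2ux)^2+2u^2-2\kappa^2-2\kappa^2x\big].\]
The right-hand side is nonnegative if $x=-1$, if $|u|=2\kappa$, or if $|y|=6\kappa$. Moreover, $\Psi\to0$ at the points of $\p V\cap\FF$. Since $\Psi(0)=-v_0^3<0$, the maximum principle forces $\overline V$ to meet $\{x=1\}$. Changing the sign of the term $2\kappa^2Z$, we find that $\overline V$ also meets $\{x=-1\}$. As $V$ is open and connected, it contains the desired path.
\end{proof}

\begin{lem}[Continuity up to the free boundary]\label{cont}
The function $\gamma$ extends to a continuous map from $\overline\LL\cap U$ to the Riemann sphere, with $\gamma(\FF)\subset\R\cup\{\infty\}$.
\end{lem}

\begin{proof}
Let $z_0\in\FF$ and let $\kappa>0$ be small. Choose $r$ such that $B_{3r}(z_0)\subset U$ and $\varrho(\gamma)\leq\kappa/2$ in $\LL\cap B_{3r}(z_0)$. Let $z,z'\in\LL\cap B_{\kappa r}(z_0)$. After a translation and a rotation, Lemma \ref{path} applies at each of these points. It gives lines $\ell\ni z$ and $\ell'\ni z'$, and two paths in $\LL$ contained in the strips of half-width $6\kappa r$ around them. The value $\gamma(z)$, and the values of $\gamma$ on the first path, are within spherical distance $C\kappa$ of the slope of $\ell$. The same holds for $z'$ and $\ell'$.

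Let $\theta$ be the angle between $\ell$ and $\ell'$. If $\sin\theta>30\kappa$, then each path crosses the strip around the other line. The two paths then meet in the parallelogram where the strips overlap. Evaluating $\gamma$ at a common point, we get $\theta\leq C\kappa$. So in all cases the spherical distance from $\gamma(z)$ to $\gamma(z')$ is at most $C\kappa$.
\end{proof}

The following estimate is the key to Theorem \ref{thm1}.

\begin{prop}[Gradient estimate]\label{grad}
Suppose that $0\in\LL$, that $Q:=\{|x|+|y|\leq r\}\subset U$, and that $|\gamma|\leq1/2$ in $\LL\cap Q$. Then
\[v(0)^2\,|\gamma_y(0)|\leq\frac8r.\]
\end{prop}

\begin{proof}
We may assume that $r=1$. Write $\gamma_0=u_0+iv_0:=\gamma(0)$, and suppose by contradiction that
\[m:=\frac1{v_0^2|\gamma_y(0)|}<\frac18.\]
Let $Q'$ be $Q$ with the two vertices $(0,\pm1)$ removed, and let $S^\pm:=\p Q\cap\{\pm x>0\}$.

\smallskip
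{\bf Step 1: A harmonic function with one sign on each half of $\p Q$.} In $\LL\cap Q'$ we have $|Z|<1$ and $1-|Z|\geq|x|/2$. Let
\[G:=\frac12\log\frac{1+Z}{1-Z},\qquad\text{so that}\qquad-\im G=\frac12\arctan\frac{2vx}{1-|Z|^2}.\]
Then $|\im G|\leq2v$. On $\LL\cap S^\pm$ we have $|Z|\geq1-3|x|/2$, hence $1-|Z|^2\leq3|x|$. Therefore
\begin{equation}\label{Gsign}
\mp\im G\geq\frac12\arctan\frac{2v}3\geq\frac v4\quad\text{on }\LL\cap S^\pm.
\end{equation}

\smallskip
{\bf Step 2: Creating a critical point.} Define real numbers $a,b$ by $2iv_0(b+iav_0)=1/\gamma_y(0)$, and consider the real cubic polynomial
\[P(w):=(w-\gamma_0)(w-\overline{\gamma_0})\big(a(w-u_0)+b\big).\]
Then $P(\gamma_0)=0$ and $P'(\gamma_0)=1/\gamma_y(0)$. Since $|a|\leq m/2$ and $|b|\leq m/4$, we have $|P'(w)|\leq2m$ for $|w|\leq1/2$. As $P(u)$ is real, $|\im P(\gamma)|\leq2mv<v/4$. Set
\[F:=P(\gamma)-G,\qquad\Psi:=\im F.\]
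By Step 1,
\begin{equation}\label{Psisign}
|\Psi|\leq3v\quad\text{in }\LL\cap Q',\qquad\pm\Psi>0\quad\text{on }\LL\cap S^\pm.
\end{equation}
At the origin, $Z=0$ and $d\gamma=\gamma_y(0)\,dZ$. Hence $F(0)=0$ and $dF(0)=0$.

\smallskip
{\bf Step 3: Counting nodal domains.} The function $\log|1-Z^2|$ is harmonic and bounded above in $\LL\cap Q^o$, and it tends to $-\infty$ at $(0,\pm1)$. So these two points can be disregarded in the maximum principle for bounded harmonic functions on open subsets of $\LL\cap Q^o$.

The function $\Psi$ does not vanish identically on the component $V_0$ of $\LL\cap Q^o$ containing $0$. Otherwise, by (\ref{Psisign}), we would have $\p V_0\subset\FF\cup\{(0,\pm1)\}$, and the maximum principle would give $v=0$ in $V_0$. Thus $F$ has a zero of finite order at least two at the origin. Hence there are four arcs issuing from the origin on which $\Psi$ has the signs $+,-,+,-$ in cyclic order.

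Let $V$ be a component of $\{z\in\LL\cap Q^o:\Psi(z)>0\}$. By (\ref{Psisign}) and the maximum principle, $\p V$ contains a point of $\LL\cap S^+$. Since $\Psi>0$ near this point, it can be reached by a path in $V$. So each of the two positive arcs can be continued to $S^+$ within $\{\Psi>0\}$. As $S^+$ is connected, we obtain a Jordan curve in $\{0\}\cup\{\Psi>0\}\cup S^+$ which leaves the origin along one positive arc and returns along the other. In the same way, the negative arcs give a Jordan curve in $\{0\}\cup\{\Psi<0\}\cup S^-$. By (\ref{Psisign}), these two closed curves meet only at the origin, and they cross there. This is impossible in the plane.
\end{proof}

\section{The free boundary of a solution of the Burgers equation}\label{sec4}

We use the following form of the reflection principle of Alexander \cite{A}, with a proof for the reader's convenience. Points of $\C^2$ are denoted by $(w,\omega)$, and $\mathbb B_\eta\subset\C^2$ is the ball of radius $\eta$ centered at $0$.

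\begin{lem}[Reflection principle]\label{refl}
Let $Y$ be a closed one-dimensional complex submanifold of $\mathbb B_\eta\setminus\R^2$ which is invariant under complex conjugation. Then there is a holomorphic function $H\not\equiv0$ near $0$, real on $\R^2$, which vanishes on $Y$ near $0$.
\end{lem}

\begin{proof}
The manifold $Y$ has countably many components, so we can choose $\lambda>0$ such that $f:=w^2+\lambda\omega^2$ is nonconstant on each of them. Then $Y\cap f^{-1}(0)$ is countable. Note also that $f>0$ on $\R^2\setminus\{0\}$. After decreasing $\eta$, we may therefore assume that $|f|>\e>0$ on $\overline Y\cap\p\mathbb B_\eta$.

Let $\Delta:=\{\tau\in\C:|\tau|<\e\}\setminus[0,\e)$. The map $f:Y\cap f^{-1}(\Delta)\to\Delta$ is proper, so it has a finite degree $d\geq0$. For $\tau\in\Delta$, write
\[\prod_{(w,\omega)\in Y\cap f^{-1}(\tau)}(X-w)=X^d+c_1(\tau)X^{d-1}+\dots+c_d(\tau),\]
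counting multiplicities. The functions $c_j$ are bounded and holomorphic, and $c_j(\overline\tau)=\overline{c_j(\tau)}$.

Let $\tau\to\tau_0\in[0,\e)$ along a sequence for which the fibers converge. Their limit consists of some real points, together with all the points of $Y\cap f^{-1}(\tau_0)$, each counted with the local degree of $f$. This collection is invariant under conjugation, so $\im c_j(\tau)\to0$. By Schwarz reflection, $c_j$ extends holomorphically to $\{|\tau|<\e\}$. We can take $H:=w^d+c_1(f)w^{d-1}+\dots+c_d(f)$.
\end{proof}

\begin{prop}[Dichotomy]\label{dich}
Suppose that $0\in\FF$ and $\gamma(0)=0$. Then one of the following holds.
\begin{enumerate}
\item[(1)] There is a horizontal segment from $0$ to $\p U$ which is contained in $\FF$ and on which $\gamma=0$.
\item[(2)] Up to a rotation by $\pi$, the set $\LL$ has near $0$ one of the forms (a), (b), (c) of Theorem \ref{thm2}. For small $y>0$,
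\begin{equation}\label{puis}
\gamma(0,y)=\begin{cases}i\alpha y^{1/2}+O(y)&\text{in cases (a), (b)},\\ \alpha e^{2\pi i/3}y^{1/3}+O(y^{2/3})&\text{in case (c)},\end{cases}
\end{equation}
where $\alpha>0$. Moreover, for each $r>0$, the set $\gamma(\LL\cap B_r(0))$ contains all $w\in\HH$ sufficiently close to $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that (1) fails. We divide the proof of (2) into three steps.

\smallskip
{\bf Step 1: Localization.} There are $a<0<b$ such that $[a,b]\times\{0\}\subset U$ and each of the points $(a,0)$, $(b,0)$ either lies outside $\overline\LL$ or has $\gamma\neq0$. By Lemma \ref{cont}, for small $\e>0$ the rectangle $R:=[a,b]\times[-\e,\e]$ lies in $U$, and $|\gamma|$ is bounded away from zero on the parts of its vertical sides in $\LL$. On its horizontal sides, $|Z+\gamma x|=\e$. So the holomorphic map
\[\Lambda:=(\gamma,Z):\LL\to\C^2\]
satisfies $|\Lambda|>\eta$ on $\LL\cap\p R$ for some $\eta>0$.

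A point $(w,\omega)$ with $w\in\HH$ determines a unique real solution $\pi(w,\omega)=(x,y)$ of $y=wx+\omega$, for which $x=-\im\omega/\im w$. Since $\pi\circ\Lambda$ is the identity, $\Lambda$ is an embedding. Thus
\[A:=\Lambda(\LL\cap R^o)\cap\mathbb B_\eta\]
is a one-dimensional complex submanifold. It is closed in $\mathbb B_\eta\setminus\R^2$, because $\Lambda$ avoids $\mathbb B_\eta$ on $\p R$ and is real on $\FF$.

\smallskip
{\bf Step 2: Finitely many analytic branches.} Apply Lemma \ref{refl} to the union of $A$ and its complex conjugate. Near $0$, the set $A$ is open and closed in $\{H=0\}\setminus\R^2$.

Parametrize each irreducible branch of $\{H=0\}$ at $0$ injectively by $t\mapsto(w(t),\omega(t))$. If the branch is not invariant under conjugation, its only real point near $0$ is $t=0$. If it is invariant, we choose the parametrization so that its real points are those with $t$ real. Hence $A$ is, near $0$, a finite union of images of punctured disks and of half-disks $\{\im t>0\}$. We have $\im w>0$ on $A$ and $w(0)=0$. This excludes punctured disks, and it forces $w'(0)>0$ on each half-disk. Therefore, near $0$,
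\[A=\bigcup_{j=1}^k\{(w,Z_j(w)):\ w\in\HH\},\]
where the $Z_j$ are distinct convergent power series with real coefficients and $Z_j(0)=0$.

By Lemma \ref{cont}, $\Lambda(z)\to0$ as $z\to0$. So a point $z=(x,y)$ close to $0$ belongs to $\LL$ if and only if one of the equations
\begin{equation}\label{root}
Z_j(w)+xw=y
\end{equation}
has a small root $w\in\HH$. Such a root must equal $\gamma(z)$. As the branches are disjoint away from $0$, there is at most one such pair $(j,w)$ for each $z$.

If $Z_j'(0)\neq0$, the only small root of (\ref{root}) is real, and we discard this index. At least one index remains, since $0\in\FF$. For each remaining index, $\pi(w,Z_j(w))\to0$ as $w\to0$ in $\HH$. This proves the last assertion of (2).

\smallskip
{\bf Step 3: Classification.} By the uniqueness of the pair $(j,w)$ at $z=0$, no $Z_j$ vanishes identically. Write $Z_j(w)=a_jw^{m_j}+\cdots$, where $a_j\neq0$ and $m_j\geq2$. For small $y>0$, the two equations $Z_j(w)=\pm y$ have $2m_j$ small roots in total, and exactly two of them are real. So $m_j-1$ of them lie in $\HH$. Uniqueness at the two points $(0,\pm y)$ gives
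\[\sum_j(m_j-1)\leq2.\]

Suppose that $m_j=2$ and $a_j<0$. Let $g(x)$ be the local maximum value of $w\mapsto Z_j(w)+xw$ near $w=0$. Then $g$ is real analytic, $g(0)=g'(0)=0$, and $g''(0)=-1/(2a_j)>0$. The two small roots of (\ref{root}) are nonreal exactly when $y>g(x)$. The case $a_j>0$ differs by a rotation by $\pi$. One such branch gives (a). Two such branches must have coefficients of opposite signs, by uniqueness, and they give (b).

The remaining possibility is a single branch with $m_j=3$. After a rotation by $\pi$, we may assume that $a_j>0$. The three small roots of (\ref{root}) are all real exactly when $x\leq0$ and $y$ lies between the two critical values of $w\mapsto Z_j(w)+xw$. This region is bounded by the curve
\[t\mapsto\big(-Z_j'(t),\,Z_j(t)-tZ_j'(t)\big)=\big(-3a_jt^2+O(t^3),\,-2a_jt^3+O(t^4)\big),\]
which gives (c). Solving (\ref{root}) at $x=0$ gives (\ref{puis}).
\end{proof}

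\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

We return to the minimizer $h$. In $\LL$, let $\bs:=\bp^{-1}(Dh)\in\Sigma$, so that $\gamma=\Gamma(\bs)$.

Fix $z_0\in\FF$. By Lemma \ref{cont}, we can choose orthonormal coordinates in which $z_0=0$ and $\gamma(0)=0$. By Lemma \ref{conf}(i), $\Gamma^{-1}(0)\cap\overline\Sigma$ is a finite subset of $\p\Sigma$. Choose $\e_0\in(0,1/2)$ so small that $\{s\in\Sigma:|\Gamma(s)|<\e_0\}$ is a disjoint union of sets $\Sigma(s_0)$, one for each $s_0$ in this finite set, with the following properties:
\begin{itemize}
\item $\Gamma$ maps $\Sigma(s_0)$ conformally onto $\{w\in\HH:|w|<\e_0\}$, and its inverse is smooth up to the boundary;
\item the closure of $\Sigma(s_0)$ contains no point of $T\setminus\{s_0\}$.
\end{itemize}
If $U\subset\Omega$ is open and $|\gamma|<\e_0$ in $\LL\cap U$, then each \emph{sheet}
\[\LL(s_0):=\{z\in\LL\cap U:\ \bs(z)\in\Sigma(s_0)\}\]
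is a union of components of $\LL\cap U$. So $(\LL(s_0),\gamma)$ is itself a free boundary solution in $U$.

Call $s_0$ \emph{active} if it is a cluster value of $\bs$ at the origin. For an active $s_0$, let $J(s_0)$ be the connected component containing $0$ of the relatively closed set
\[\{z\in\FF:\ y=0,\ s_0\text{ is a cluster value of }\bs\text{ at }z\}.\]
Let $c(s_0)$ be the limit of the first component of $\bp$ at $s_0$. This limit exists by Lemma \ref{conf}(ii) and (iii). If $s_0\in T$, then $c(s_0)$ is the maximum or the minimum of $p_1$ on $N$.

\begin{lem}\label{sheet}
Let $s_0$ be active. Then one of the following holds.
\begin{enumerate}
\item[(1)] $J(s_0)$ contains a segment from $0$ to $\p\Omega$, along which $h_x=c(s_0)$.
\item[(2)] The sheet $\LL(s_0)$ satisfies alternative (2) of Proposition \ref{dich} at the origin.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $J(s_0)$ is compact. Since $\gamma=0$ on it, it has a neighborhood $U\subset\Omega$ such that $|\gamma|<\e_0$ in $\LL\cap U$. Apply Proposition \ref{dich} to $\LL(s_0)$ in $U$. A segment as in its first alternative would lie in $J(s_0)$ and reach $\p U$, which is impossible. So (2) holds.

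If $J(s_0)$ is not compact, it contains a segment from $0$ to $\p\Omega$. It remains to show that $h_x(z_1)$ exists and equals $c(s_0)$ at every $z_1\in J(s_0)$. Given $0<\e<\e_0$, choose a disk $U=B_{2r}(z_1)\subset\Omega$ in which $|\gamma|\leq\e$ on $\LL$ and $|h_x-c(s_0)|\leq\e$ on $\LL(s_0)$.

By (\ref{Burg}), $du\wedge dv=v|\gamma_y|^2\,dx\wedge dy$ and $|Du|\leq2|\gamma_y|$. For $\chi\in C_c^\infty(U)$ and $\tau>0$, Stokes' theorem gives
\[\int_{\{v>\tau\}}\chi^2v|\gamma_y|^2=\int2\chi\,(v-\tau)_+\,d\chi\wedge du\leq4\int_{\{v>\tau\}}|\chi||D\chi|\,v|\gamma_y|.\]
Applying the Cauchy-Schwarz inequality and letting $\tau\to0$, we see that $v|\gamma_y|^2$ is integrable on $\LL\cap B_r(z_1)$. Hence so is $v|u_y|$.

Now consider the trajectories of $dy/dx=u(x,y)$ in $\LL\cap B_r(z_1)$ which start from a short vertical segment in $\LL(s_0)$ close to $z_1$. The imaginary part of (\ref{Burg}) is $v_x+(uv)_y=0$. So the flow preserves the measure $v\,dy$, and $\frac{d}{dx}\log v=-u_y$ along it. By the integrability of $v|u_y|$ and Fubini's theorem, $\log v$ is bounded along almost every trajectory. Such a trajectory does not reach $\FF$, so it stays in $\LL(s_0)$ until it leaves $B_r(z_1)$. Along it,
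\[\Big|\frac{dy}{dx}\Big|\leq\e\qquad\text{and}\qquad\Big|\frac{dh}{dx}-c(s_0)\Big|\leq C\e,\]
where $C$ depends only on $N$. Letting the starting point tend to $z_1$, we obtain
\[|h(z_1+(t,0))-h(z_1)-c(s_0)t|\leq C\e|t|\qquad\text{for }|t|\leq r/2.\]
As $\e$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The curves in (A) contain no segment, so (A) and (B) exclude each other. If Lemma \ref{sheet}(1) holds for some active $s_0$, then (B) holds. Otherwise, near the origin, $\FF$ is the union of the free boundaries of the active sheets, and none of these contains a segment. Proposition \ref{dich}, applied to $\LL$ itself, then gives (A). The rates for $\delta(Dh)$ follow from (\ref{puis}) and (\ref{compare}).

In cases (a) and (b), the points $(0,y)$ with $y>0$ small lie in a single sheet $\LL(s_0)$. If the $x$-axis is not perpendicular to a side of $N$, then $s_0\notin T$ by Lemma \ref{conf}(iii). Use $w=\Gamma(s)$ as a coordinate near $s_0$. Then $d\zeta_2=w\,d\zeta_1$, so $\beta:=\frac{d\zeta_1}{dw}(0)$ is real and nonzero by Lemma \ref{conf}(ii). Since $\bp=(\im\zeta_2,-\im\zeta_1)$, we have
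\begin{equation}\label{pexp}
\bp-\bp(s_0)=\Big(\frac\beta2\im(w^2)+O(|w|^3),\ -\beta\im w+O(|w|^2)\Big).
\end{equation}
By (\ref{puis}), $h_y(0,y)=a-\alpha\beta y^{1/2}+O(y)$ for a constant $a$. Integration gives (\ref{PT}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We divide the proof into four steps.

\smallskip
{\bf Step 1: Proof of (i).} It suffices to work near a point $z_0\in\FF$, normalized as above. Choose $r$ such that $B_{2r}(0)\subset\Omega$ and $|\gamma|<\e_0$ in $\LL\cap B_{2r}(0)$. Apply Proposition \ref{grad} at each point of $\LL\cap B_r(0)$. Since $\gamma_x=-\gamma\gamma_y$, we get
\begin{equation}\label{Ds}
|D\bs|\leq C|D\gamma|\leq Cv^{-2}\quad\text{in }\LL\cap B_r(0).
\end{equation}
By Lemma \ref{conf}(iv), we have $\delta(Dh)\leq Cv$ and $|D(\delta(Dh))|\leq C|D\bs|$ there. So the gradient of $\delta(Dh)^3$ is bounded in $\LL\cap B_r(0)$. This function is continuous and vanishes outside $\LL$. Hence it is Lipschitz in $B_r(0)$.

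\smallskip
{\bf Step 2.} We show that $Dh\in\mathscr P\cup\mathscr G$ in $\Omega_0\setminus\overline\LL$. As $h\in C^1(\Omega_0)$, it follows that $Dh$ is locally constant there.

If the claim fails at $z_1$, then $Dh\in\p N\setminus\mathscr P$ in a neighborhood of $z_1$. Let $\ell$ be an affine function with $D\ell\in N^o$ and $\ell(z_1)=h(z_1)$. The function $g:=\max\{\underline h,\min\{\overline h,\ell\}\}$ is admissible, and it equals $\ell$ near $z_1$. By convexity, the quotient
\[\frac{\sigma(Dh+t(Dg-Dh))-\sigma(Dh)}{t}\]
is bounded above and decreases as $t\downarrow0$. Near $z_1$ it tends to $-\infty$, by (\ref{empty}) and \cite[Theorem 23.3]{R}. So $h+t(g-h)$ has less energy than $h$ for small $t>0$, a contradiction.

\smallskip
{\bf Step 3.} We show that if $z_0\in\FF\cap\Omega_0$, then no $s_0\in T$ is active.

Suppose that $s_0\in T$ is active. In case (1) of Lemma \ref{sheet}, there is a horizontal segment from $0$ to $\p\Omega$ along which $h_x$ equals the maximum or the minimum of $p_1$ on $N$. For every admissible $g$, the difference $g-h$ is monotone along this segment, in a direction independent of $g$, and it vanishes at the endpoint on $\p\Omega$. So $h(0)=\underline h(0)$ or $h(0)=\overline h(0)$, contradicting $0\in\Omega_0$.

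In case (2) of Lemma \ref{sheet}, the map $\bs$ takes, in every neighborhood of $0$, all the values in $\Sigma$ close enough to $s_0$. By Lemma \ref{conf}(iii), $Dh$ is then discontinuous at $0$. This contradicts $h\in C^1(\Omega_0)$.

\smallskip
{\bf Step 4: Proof of (ii).} By Step 2 and the smoothness of $h$ in $\LL$, it suffices to work near $z_0=0\in\FF\cap\Omega_0$. Let $p_0:=Dh(0)$. By Step 3, every active $s_0$ lies outside $T$, and by continuity $\bp(s_0)=p_0$. Near the origin only active sheets occur, and $\bp$ is smooth on the closures of the corresponding sets $\Sigma(s_0)$. Using (\ref{Ds}), we get, for small $r$,
\[|Dh-p_0|\leq Cv\qquad\text{and}\qquad|D^2h|\leq Cv^{-2}\quad\text{in }\LL\cap B_r(0).\]
Outside $\LL$ we have $Dh=p_0$ near the origin. This follows on $\FF$ from the first inequality, and off $\overline\LL$ from Step 2 and the continuity of $Dh$.

Therefore $|Dh-p_0|^2(Dh-p_0)$ is continuous, vanishes outside $\LL$, and has bounded gradient in $\LL$. So it is Lipschitz near the origin. The inverse of the map $p\mapsto|p|^2p$ is H\"older continuous with exponent $1/3$, and hence $Dh\in C^{1/3}$ near the origin.
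\end{proof}

\section{Sharpness}\label{sec6}

\begin{proof}[Proof of Proposition \ref{sharp}]
Fix $s_0\in\p\Sigma\setminus T$, and rotate coordinates so that $\Gamma(s_0)=0$. Near $s_0$, regard $\zeta=(\zeta_1,\zeta_2)$ and $\bp$ as functions of $w=\Gamma(s)$. For small $w\in\overline\HH$ we have $\re\zeta(w)\in\p\sigma(\bp(w))$. Indeed, $\re\zeta=D\sigma(\bp)$ for $w\in\HH$, and the graph of $\p\sigma$ is closed.

Let $\gamma$ be a continuous map from a small disk $B$ centered at $0$ to $\overline\HH$, with $\gamma(0)=0$. Suppose that $\gamma$ is a smooth solution of (\ref{Burg}) outside finitely many $C^1$ arcs. Then the continuous vector field $\zeta(\gamma)$ is divergence free outside these arcs, and hence in $B$ in the sense of distributions. Its imaginary part shows that $\bp(\gamma)=Dh$ for some $h\in C^1(\overline B)$. Its real part gives
\[\int_B\big(\sigma(Dg)-\sigma(Dh)\big)\geq\int_B\re\zeta(\gamma)\cdot D(g-h)=0\]
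for every admissible $g$ equal to $h$ on $\p B$. So $h$ is a minimizer, and its liquid region is $\{\im\gamma>0\}$. It remains to choose $\gamma$.

\smallskip
{\bf Case (i).} Let $\gamma$ be the root of
\[\gamma^3+x\gamma=y\]
in $\HH$ when $4x^3+27y^2>0$, and the middle real root otherwise. This function is continuous, and implicit differentiation gives (\ref{Burg}) off the cusp $4x^3+27y^2=0$. Call the resulting minimizer $h_1$. On the $y$-axis, $\im\gamma\approx|y|^{1/3}$, so $\delta(Dh_1(0,y))\approx|y|^{1/3}$ by (\ref{compare}).

Suppose that $h_1$ equals an obstacle at the origin. Since $B$ is convex, there is a radius of $B$, with direction $e$, along which $Dh_1\cdot e$ equals the maximum or the minimum of $p\cdot e$ on $N$. This radius avoids the liquid region, so it lies on the negative $x$-axis. But by (\ref{pexp}), the first component of $\bp-\bp(s_0)$ takes both signs, so $\p_xh_1(0)$ is not an extreme value of $p_1$ on $N$. Hence $0\in\Omega_0$.

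\smallskip
{\bf Case (ii).} Consider the equation
\[\omega^3+x\omega^2=y.\]
If $y<\min\{0,4x^3/27\}$, it has a single real root $\omega_0$, which is negative, and two nonreal roots $\omega,\overline\omega$. The coefficient of $\omega$ in the cubic is zero, so $2\omega_0\re\omega+|\omega|^2=0$ and $\re\omega>0$. In this region we choose the root $\omega$ in the open first quadrant. Elsewhere we choose the largest real root, which is nonnegative.

The resulting function $\omega$ is continuous. Off the graph $y=\min\{0,4x^3/27\}$, it is a simple root and satisfies $\omega_x+\omega^2\omega_y=0$. Thus $\gamma:=\omega^2$ solves (\ref{Burg}) there, and $\im\gamma>0$ exactly below the graph. The resulting minimizer $h_2$ has the required free boundary.
\end{proof}

\end{document}
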